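\documentclass[11pt,leqno]{amsart}
\usepackage[top=2.4cm,bottom=1.9cm,left=2.5cm,right=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\e}{\varepsilon}

\title[Non-uniqueness for the Euler equations in one dimension]{The non-uniqueness of entropy solutions for the Euler equations in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
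Every Riemann problem for the one-dimensional Euler equations of a polytropic gas whose classical solution contains a shock, however weak, has infinitely many bounded entropy solutions. The same is true for the isentropic equations with the energy inequality. Thus, in contrast with the Burgers equation, one convex entropy does not select a solution of a genuinely nonlinear system. The proof rests on a laminate of infinite order in which the two acoustic families alternate.
\end{abstract}

\maketitle

\section{Introduction}
In Lagrangian coordinates the one-dimensional flow of an inviscid gas obeys
\begin{equation}\label{E_full}
\tau_t-v_x=0,\qquad v_t+p_x=0,\qquad \Big(e+\frac{v^2}{2}\Big)_t+(pv)_x=0,
\end{equation}
where $\tau>0$ is the specific volume and $v$ is the velocity. For a polytropic gas with exponent $\gamma>1$ and entropy $S$ we have $p=\tau^{-\gamma}\exp S$ and $e=\tau p/(\gamma-1)$. The second law of thermodynamics requires
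\begin{equation}\label{E_full_ent}
\mu:=-S_t\le 0 .
\end{equation}
This implies $h(S)_t\ge0$ for every nondecreasing function $h$. The isentropic model is the system
\begin{equation}\label{E_iso}
\tau_t-v_x=0,\qquad v_t+p(\tau)_x=0,
\end{equation}
where $p$ is smooth on $(0,\infty)$ and $p'<0<p''$, so that \eqref{E_iso} is strictly hyperbolic and genuinely nonlinear. Its natural convex entropy is the energy: with $e'=-p$, one requires
\begin{equation}\label{E_iso_ent}
\mu:=\Big(e(\tau)+\frac{v^2}{2}\Big)_t+(p(\tau)v)_x\le 0 .
\end{equation}

\begin{definition}
An \emph{entropy solution} of \eqref{E_full} is a bounded map $U=(\tau,v,S)\in C^0([0,\infty);L^1_\loc(\R))$, with $\inf\tau>0$, which satisfies \eqref{E_full} and \eqref{E_full_ent} in the sense of distributions for $t>0$. Entropy solutions $U=(\tau,v)$ of \eqref{E_iso} are defined in the same way, using \eqref{E_iso_ent}.
\end{definition}

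By a theorem of Wagner \cite{Wagner}, the passage to Eulerian coordinates is a one-to-one correspondence between bounded weak solutions away from the vacuum, and it preserves the entropy inequalities. Our results therefore apply to both formulations.

Data of small total variation have a global entropy solution \cite{Glimm}, which is unique among solutions of small variation \cite{BDL}. Lipschitz solutions are unique among all entropy solutions \cite{Daf79,DiP79}. For solutions with shocks, the uniqueness theorems based on the physical entropy ask something more of the competitor: locally bounded variation in \cite{DiP79,CFL}, and a strong trace property in \cite{LV,CKV}. For the Burgers equation nothing more is needed, since a bounded weak solution which dissipates one strictly convex entropy dissipates all of them \cite{Panov,DOW}. Marconi \cite{Marconi} proved that the entropy production of solutions to the Burgers equation with finite entropy production is concentrated on countably many Lipschitz curves. He deduced from this a new proof of the one-entropy theorem in that class, and he pointed to its extension to systems as the motivation for such proofs; see also \cite{KV} and \cite[Section 8]{Bressan}.

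A companion question concerns compactness. Bounded sequences of solutions of \eqref{E_iso} are compact in $L^1_\loc$ when all the entropy productions are controlled \cite{DiP83}. Following DiPerna \cite{DiP85}, Kirchheim, M\"uller and \v Sver\'ak \cite[Section 7]{KMS} considered what remains if only the energy is controlled. This leads to a surface $K$ of $3\times2$ matrices and to the problem of whether its rank-one convex hull is locally trivial. The set $K$ carries nontrivial null Lagrangian measures \cite{LP19}. On the other hand it contains none of the $T_N$ configurations on which convex integration usually relies: see \cite{LP20} for $N=4$, \cite{JT} for $N=5$ and \cite{Krupa} for all $N$.

In two or more space dimensions entropy solutions of the Euler equations are not unique \cite{DLS,CDK,KKMM}, but those constructions use oscillations in a transversal direction. In one dimension, non-unique continuous solutions were found in \cite{CVY} for systems on which no convex entropy inequality is imposed. The closest result to ours is due to Krupa \cite{Krupa}. By a computer-assisted search he found a pressure law for which a Riemann problem for \eqref{E_iso}, \eqref{E_iso_ent} has infinitely many solutions. That pressure is not convex, and the method cannot apply to a convex one, because it uses a $T_6$ configuration.

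We prove that uniqueness fails for the physical equations, in the presence of any shock. By the classical solution of a Riemann problem we mean the self-similar solution of Lax.

\begin{theorem}\label{T_full}
Let $\gamma>1$ and consider a Riemann problem for \eqref{E_full} whose classical solution has no vacuum and contains a shock. Then this problem has infinitely many entropy solutions. They can be chosen with values in any given neighborhood of the range of the classical solution.
\end{theorem}

For general pressure laws we use the nondegeneracy condition
\begin{equation}\label{E_H}
5(p'')^2\ne 4p'p''' .
\end{equation}
It is needed only at the state behind the shock. For $p=\tau^{-\gamma}$ we have $5(p'')^2-4p'p'''=\gamma^2(\gamma+1)(\gamma-3)\tau^{-2\gamma-4}$, so that \eqref{E_H} means $\gamma\neq3$. The exponent $\gamma=3$ is treated separately.

\begin{theorem}\label{T_iso}
The statement of Theorem \ref{T_full} holds for \eqref{E_iso} if $p$ satisfies \eqref{E_H} or if $p=\tau^{-3}$. In particular it holds for $p=\tau^{-\gamma}$ with any $\gamma\ge1$.
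\end{theorem}

Hence neither genuine nonlinearity nor small oscillation allows one to drop the regularity assumptions in the uniqueness theorems quoted above. The initial discontinuity is not essential:

\begin{corollary}\label{C_Lip}
For the systems in Theorems \ref{T_full} and \ref{T_iso} there are Lipschitz initial data, arbitrarily close to any given constant state in $W^{1,\infty}$ and in total variation, which have infinitely many entropy solutions.
\end{corollary}

The next result shows that the rectifiability theorem of \cite{Marconi} has no analogue for these entropy solutions, and it answers the compactness question in the negative.

\begin{theorem}\label{T_structure}
Consider \eqref{E_full} with $\gamma\ne3$, or \eqref{E_iso} under the assumption \eqref{E_H}.
\begin{enumerate}
\item The solutions in Theorems \ref{T_full} and \ref{T_iso} can be chosen so that $\mu$ has a nonzero absolutely continuous part. In particular $\mu$ is not concentrated on countably many Lipschitz curves.
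\item Every neighborhood of a constant state contains the ranges of a sequence of entropy solutions with $\mu=0$, no subsequence of which converges in $L^1_\loc$.
\end{enumerate}
\end{theorem}

One may try to restore uniqueness by the entropy rate criterion of Dafermos \cite{Daf73}, which selects the solution that dissipates fastest. In two dimensions this criterion rejects the classical solution of some Riemann problems when $1\le\gamma<3$ \cite{CK}. In the same range of exponents it rejects every single shock, already in one dimension.

\begin{theorem}\label{T_rate}
Let $p=\tau^{-\gamma}$ with $1\le\gamma<3$, and consider a Riemann problem for \eqref{E_iso} whose classical solution is a single shock. There are entropy solutions of this problem whose dissipation $-\mu((0,T)\times\R)$ is strictly larger than that of the shock for every $T>0$.
\end{theorem}

The mechanism is the following. A square wave of amplitude $a$ in one acoustic family consists of alternating shocks and rarefaction shocks, which dissipate and produce energy at a rate of order $a^3$. Superpose on it much finer waves of the opposite family, with amplitude of order $a^{3/2}$ and stronger in the compressed layers. These waves carry the energy released by each shock to the neighboring rarefaction shock, so that the balance is exact on both. The finer waves have the same defect, which is repaired in the same way, and the amplitudes $a,a^{3/2},a^{9/4},\dots$ are summable. The process never returns to its starting point, which is why no $T_N$ configuration is needed. To start it, we divert a small part of the energy dissipated by the given shock.

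The splitting described above (Lemma \ref{L_split}) is the new ingredient. It is reminiscent of the iteration of Nash \cite{Nash} and of the staircase laminates of Faraco \cite{Faraco}. The passage from laminates to exact solutions follows the in-approximation method of Gromov and M\"uller--\v Sver\'ak \cite{Gromov,MS}, with estimates at every time as in \cite{DLS}. Fan subsolutions and focusing compression waves are used as in \cite{CDK}. We do not claim that our solutions are vanishing viscosity limits.

\section{Laminates of acoustic waves}
We treat the two systems together. Let $e=e(\tau,S)$ and $p=-\partial_\tau e$, where in the isentropic case nothing depends on $S$. Primes on $p$ and on other functions of $(\tau,S)$ denote derivatives in $\tau$, and $c=\sqrt{-p'}$. For $Z=(\tau,v,\pi,E,Q)\in\R^5$ we introduce the linear operator and the constitutive set
\[
\cL Z:=(\tau_t-v_x,\ v_t+\pi_x,\ E_t+Q_x),\qquad
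K_S:=\Big\{\pi=p,\ E=e+\frac{v^2}{2},\ Q=pv\Big\}.
\]
The plane waves $h(x-st)\,\n$ belong to the kernel of $\cL$ when
\[
\n=\n(s,\beta):=(1,-s,-s^2,\beta,s\beta),\qquad s,\beta\in\R .
\]
A segment in $\R^5$ is called \emph{admissible} if it is parallel to one of these vectors. The set $K_S$ is the common zero set of
\[
R:=\pi-p,\qquad D:=E-\frac{v^2}{2}-e,\qquad F:=Q-\pi v .
\]
We also set
\[
k:=\frac{2c^2}{p''},\qquad \kappa:=cp'',\qquad V:=\frac{2R}{p''},\qquad \zeta:=D-c^2V=D-kR,\qquad X^\pm:=cD\mp F .
\]
The average of a weak sound wave with speed $\pm c$ has $V$ close to the variance of $\tau$, while $\zeta$ and $X^\pm$ are of higher order. This explains the next definition. We fix a state $U_*=(\tau_*,v_*,S_*)$ at which \eqref{E_H} holds and we put $L:=4(1+2c(U_*))$.

\begin{definition}
Given $\delta,r>0$, let $\cO^\pm$ be the set of pairs $(Z,S)$ such that $V>0$ and, with $a:=\sqrt V$,
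\[
|\zeta|<\delta a^3,\qquad |X^\pm-\kappa a^3|<\delta a^3,\qquad |\tau-\tau_*|+|v-v_*|+La<r,\qquad |S-S_*|<r .
\]
We call $a=a(Z,S)$ the \emph{amplitude}, and we set $\cO:=\cO^+\cup\cO^-$.
\end{definition}

For small $r$ these sets are open and bounded, and $|R|+|D|+|F|\le Ca^2$ on them. Here and below $C$ depends only on the equation of state and on $U_*$.

\begin{lemma}\label{L_split}
There is $\delta>0$ such that the following holds for all sufficiently small $r$. If $(Z,S)\in\cO^\pm$ has amplitude $a$, then $Z$ is an interior point of an admissible segment whose endpoints $Z_-,Z_+$ satisfy, for $j\in\{-,+\}$,
\[
(Z_j,S)\in\cO^\mp,\qquad |Z_j-Z|\le Ca,\qquad a(Z_j,S)\le Ca^{3/2}\le \frac a4 .
\]
\end{lemma}

\begin{proof}
The symmetry $(v,Q,s)\mapsto(-v,-Q,-s)$ exchanges $X^+$ and $X^-$, so we may assume $(Z,S)\in\cO^+$. We write $\zeta=a^3\hat\zeta$ and $X^+=a^3\hat X$, so that $|\hat\zeta|<\delta$ and $|\hat X-\kappa|<\delta$. The value of $S$ is fixed, and coefficients without argument are evaluated at the point $Z$.

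Step 1. We expand the defects along the line $Z+y\,\n(s,\beta)$, regarding them as functions of $y$. With $b:=\beta+sv+p$, a direct substitution gives
\begin{align*}
R(y)&=R(0)-s^2y-\big(p(\tau+y)-p\big),\\
D(y)&=D(0)+by-\frac{s^2}{2}y^2-\big(e(\tau+y)-e+py\big),\\
F(y)&=F(0)+s\big(b+R(0)\big)y-s^3y^2 .
\end{align*}
In particular
\begin{equation}\label{E_area}
\frac{d}{dy}(sD-F)=-sR .
\end{equation}
We replace $(y,s,b)$ by new variables $(Y,\lambda,\omega)$, defined by
\[
y=aY,\qquad s=\Big(c^2+\frac{p''}{2}a\lambda\Big)^{1/2},\qquad b=-c^2a\lambda+a^2\omega ,
\]
and we set $P(Y):=1-\lambda Y-Y^2$. Recall that $R(0)=p''a^2/2$, $D(0)=c^2a^2+a^3\hat\zeta$ and $F(0)=cD(0)-a^3\hat X$. Taylor's formula and \eqref{E_area} yield
\begin{align}
R(y)&=\frac{p''}{2}a^2P(Y)-\frac{p'''}{6}a^3Y^3+O(a^4),\label{E_R}\\
D(y)&=c^2a^2P(Y)+a^3\Big(\hat\zeta+\omega Y-\frac{p''}{4}\lambda Y^2+\frac{p''}{6}Y^3\Big)+O(a^4),\label{E_D}\\
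(sD-F)(y)&=a^3\Big(\hat X+\frac{\kappa}{4}\lambda-\frac{\kappa}{2}\int_0^YP\Big)+O(a^4).\label{E_flux}
\end{align}
Each remainder is $a^4$ times a smooth function of $(a,Y,\lambda,\omega,\hat\zeta,\hat X,\tau,S)$, up to $a=0$. Since
\begin{equation}\label{E_X}
X^-(y)=\big(c(\tau+y)+s\big)D(y)-(sD-F)(y),
\end{equation}
we obtain
\begin{equation}\label{E_first}
a^{-2}\big(X^--\kappa|V|^{3/2}\big)(y)=2c^3P(Y)+O(a).
\end{equation}
Moreover, with $g:=(p''+kp''')/6$, it follows from \eqref{E_R} and \eqref{E_D} that
\[
a^{-3}\zeta(y)=\hat\zeta+\omega Y-\frac{p''}{4}\lambda Y^2+gY^3-\frac{k'p''}{2}YP(Y)+O(a).
\]
Modulo $P$ we have $Y^2\equiv1-\lambda Y$ and $Y^3\equiv-\lambda+(1+\lambda^2)Y$. Hence, for a polynomial $P_1$ with smooth coefficients,
\begin{equation}\label{E_second}
a^{-3}\zeta(y)=\hat\zeta-\Gamma\lambda+(\omega+g+\Gamma\lambda^2)Y+P_1(Y)P(Y)+O(a),
\end{equation}
where
\[
\Gamma:=\frac{p''}{4}+g=\frac{5(p'')^2-4p'p'''}{12p''}\ne0 .
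\]

Step 2. We look for $Y_-,Y_+,\lambda,\omega$ such that the left-hand sides of \eqref{E_first} and \eqref{E_second} vanish both at $Y=Y_-$ and at $Y=Y_+$. These four equations are of class $C^1$ in the unknowns and in the parameters $(a,\hat\zeta,\hat X,\tau,S)$, up to $a=0$. At $a=0$, after dividing the first two by $2c^3$ and subtracting multiples of them from the other two, they read
\[
P(Y_\pm)=0,\qquad \hat\zeta-\Gamma\lambda+(\omega+g+\Gamma\lambda^2)Y_\pm=0 .
\]
For $\hat\zeta=0$ this system has the solution $Y_\pm=\pm1$, $\lambda=0$, $\omega=-g$. At this solution the Jacobian matrix with respect to $(Y_-,Y_+,\lambda,\omega)$ is block triangular, with diagonal blocks
\[
\begin{pmatrix}2&0\\0&-2\end{pmatrix}\qquad\mbox{and}\qquad\begin{pmatrix}-\Gamma&-1\\-\Gamma&1\end{pmatrix}.
\]
It is therefore invertible. If $\delta$ and $r$ are small, the implicit function theorem provides a solution with $\omega$ bounded and
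\[
Y_\pm=\pm1+O(\delta+r),\qquad \lambda=O(\delta+r).
\]
We set $y_\pm:=aY_\pm$ and $Z_\pm:=Z+y_\pm\n(s,\beta)$. Then $y_-<0<y_+$ and $|Z_\pm-Z|\le Ca$.

Step 3. It remains to check that $(Z_\pm,S)\in\cO^-$. At the two endpoints we have $\zeta=0$ and $X^-=\kappa|V|^{3/2}$ by construction, and $V=O(a^2)$ by \eqref{E_R}. Thus \eqref{E_X} gives
\[
(sD-F)(y_\pm)=\big(2c^3+O(a)\big)V(y_\pm).
\]
On the other hand $\int_0^{\pm1}(1-Y^2)\,dY=\pm\frac23$, so that by \eqref{E_flux}
\[
(sD-F)(y_\pm)=a^3\Big(\kappa\mp\frac{\kappa}{3}+O(\delta+r)\Big).
\]
For small $\delta$ and $r$ we conclude that $0<V(y_\pm)\le Ca^3$. The amplitude of $Z_\pm$ is therefore at most $Ca^{3/2}$, which is less than $a/4$ if $r$ is small. Finally, from $Z$ to $Z_\pm$ the quantity $|\tau-\tau_*|+|v-v_*|$ increases by at most $(1+s)|y_\pm|\le La/2$, while $L$ times the amplitude decreases by at least $3La/4$. Hence $(Z_\pm,S)\in\cO^-$.
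\end{proof}

From now on $\delta$ and $r$ are as in Lemma \ref{L_split}.

\begin{remark}
Fix $S$ and identify $Z$ with the matrix with rows $(\tau,v)$, $(v,-\pi)$, $(E,-Q)$. Then $K_S$ is the set studied in \cite{KMS}, and admissible segments are rank-one segments. Iterating Lemma \ref{L_split}, we see that a rank-one convex function which is nonpositive on the part of $K_S$ near $U_*$ is nonpositive at every $Z$ with $(Z,S)\in\cO$. So the rank-one convex hull is not locally trivial.
\end{remark}

The following localization of plane waves is standard. A \emph{tilted square} is an open square in the $(t,x)$ plane with sides parallel to the lines $x=\pm t$. The \emph{sections} of a set are its intersections with the lines $t=\mathrm{const}$.

\begin{lemma}\label{L_wave}
Let $T$ be a tilted square, $\n=\n(s,\beta)$, $y_-<0<y_+$ and $\rho>0$. There are $W\in C_c^\infty(T;\R^5)$ and a compact set $G\subset T$ such that:
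\begin{enumerate}
\item $\cL W=0$;
\item $W$ is everywhere within distance $\rho$ of the segment $[y_-,y_+]\n$, and on $G$ it is within distance $\rho$ of $\{y_-\n,y_+\n\}$;
\item every section of $\overline T\setminus G$ has measure at most $\rho$.
\end{enumerate}
Moreover $W$ can be taken arbitrarily close to $0$ in the weak$^*$ topology of $L^\infty$.
\end{lemma}

\begin{proof}
Let $\theta>0$. Choose a smooth $1$-periodic function $h$ with zero mean and values in $[y_-,y_+]$, which takes values in $\{y_-,y_+\}$ outside a fraction $\theta$ of the period. Let $H$ be periodic with $H''=h$. Let $\chi\in C_c^\infty(T;[0,1])$ be equal to $1$ at distance at least $\theta$ from $\partial T$. We define
\[
\varphi:=N^{-2}\chi H(N(x-st)),\qquad \psi:=\beta N^{-1}\chi H'(N(x-st)),\qquad W:=(\varphi_{xx},\varphi_{xt},-\varphi_{tt},\psi_x,-\psi_t).
\]
Then $\cL W=0$ and $W=\chi h(N(x-st))\n+O(1/N)$ uniformly. Let $G$ be the set where $\chi=1$ and $h(N(x-st))\in\{y_-,y_+\}$. No side of $T$ is parallel to the $x$ axis, so the sections of $\overline T\setminus G$ have measure $O(\theta)$, uniformly in $N\ge1$. It suffices to take first $\theta$ small and then $N$ large.
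\end{proof}

The next proposition turns any continuous field with values in $\cO$ into a field with values in the constitutive set, without changing its image under $\cL$.

\begin{proposition}\label{P_ci}
Let $\Omega$ be either $\R^2$ or a wedge $\{st<x<s't\}$ with $s<s'$, and let $(\bar Z,S):\Omega\to\cO$ be continuous. There is a bounded sequence of nonzero maps $W_j\in L^\infty(\R^2;\R^5)\cap C^0(\R;L^1_\loc(\R))$, vanishing outside $\Omega$, such that:
\begin{enumerate}
\item $\cL W_j=0$ in $\R^2$, and $W_j\to0$ weakly$^*$;
\item for every $t$ and a.e. $x$ with $(t,x)\in\Omega$, the point $\bar Z+W_j$ belongs to $K_S$ and satisfies $|\tau-\tau_*|+|v-v_*|\le r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cU$ be the set of pairs $(Z,S)$ such that $Z$ lies on an admissible segment whose endpoints, paired with $S$, belong to $\cO$. Translates of admissible segments are admissible, so $\cU$ is open. It is bounded, it contains $\cO$, and $|\tau-\tau_*|+|v-v_*|<r$ on it. Let $d$ be a distance inducing the weak$^*$ topology on a large ball of $L^\infty(\Omega)$, and fix $\e>0$.

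Step 1. Starting from $Z_0=\bar Z$ and $G_0=\emptyset$, we construct maps $Z_n$ and compact sets $G_n\subset\Omega$ with the following properties, where $a_n:=a(Z_n,S)$:
\begin{itemize}
\item[(a)] $Z_n-\bar Z\in C_c^\infty(\Omega)$, $\cL(Z_n-\bar Z)=0$, and $(Z_n,S)\in\cU$ in $\Omega$;
\item[(b)] $(Z_n,S)\in\cO$ on $G_n$, and the sections of $(\Omega\cap[-n,n]^2)\setminus G_n$ have measure at most $2^{-n}$;
\item[(c)] $a_{n+1}\le a_n/2$ and $|Z_{n+1}-Z_n|\le Ca_n$ on $G_n\cap G_{n+1}$;
\item[(d)] $d(Z_{n+1},Z_n)\le2^{-n-1}\e$.
\end{itemize}

Given $Z_n$ and $G_n$, take a compact set $A\subset\Omega$ such that the sections of $(\Omega\cap[-n-1,n+1]^2)\setminus A$ have measure at most $2^{-n-2}$. For each $\xi\in A$ choose an admissible segment $Z_n(\xi)+[y_-,y_+]\n$, with $y_-<0<y_+$, whose endpoints paired with $S(\xi)$ lie in $\cO$. If $(Z_n,S)(\xi)\in\cO$ we take the segment of Lemma \ref{L_split}; otherwise we use the definition of $\cU$.

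By continuity there are $\rho_\xi>0$ and an open neighborhood $N_\xi\Subset\Omega$ of $\xi$ such that, for $\xi'\in N_\xi$ and $|w|\le\rho_\xi$, the pair
\[
\big(Z_n(\xi')+y\n+w,\ S(\xi')\big)
\]
belongs to $\cU$ for all $y\in[y_-,y_+]$, and to $\cO$ for $y=y_\pm$. If $\xi\in G_n$, Lemma \ref{L_split} allows us to require also that for $y=y_\pm$ this pair has amplitude at most $a_n(\xi')/2$ and that $|y\n+w|\le Ca_n(\xi')$. If $\xi\notin G_n$, we require $N_\xi\cap G_n=\emptyset$.

Now tile the plane by tilted squares so small that each of the finitely many closed squares meeting $A$ is contained in some $N_\xi$. In each of these squares we apply Lemma \ref{L_wave} with the segment chosen at $\xi$ and with a sufficiently small $\rho\le\rho_\xi$. Let $Z_{n+1}-Z_n$ be the sum of the resulting maps $W$, and let $G_{n+1}$ be the union of the sets $G$. Then (a)--(d) hold.

Step 2. Fix $M\in\mathbb N$, let $n\ge2M$ and put $i:=\lceil n/2\rceil$. By (c), on $G_i\cap\dots\cap G_{n+1}$ we have $a_n\le C2^{-n/2}$ and $|Z_{n+1}-Z_n|\le C2^{-n/2}$. By (b), the rest of $\Omega\cap[-M,M]^2$ has sections of measure at most $2^{1-i}$. Since $\cU$ is bounded, it follows that
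\[
\sup_{|t|\le M}\int_{\{|x|\le M,\ (t,x)\in\Omega\}}\Big(|Z_{n+1}-Z_n|+\big(|R|+|D|+|F|\big)(Z_n,S)\Big)\,dx\le C(1+M)2^{-n/2}.
\]
Therefore $Z_n-\bar Z$, extended by zero, converges in $C^0_\loc(\R;L^1_\loc)$ to a bounded map $W$. This map satisfies $\cL W=0$ and (2), and $d(\bar Z+W,\bar Z)\le\e$. It is not zero, because $R(\bar Z,S)>0$. Taking $\e=1/j$ concludes the proof.
\end{proof}

\section{Non-uniqueness for the Riemann problem}
Let $U_L,U_R$ be Riemann data as in Theorem \ref{T_full} or Theorem \ref{T_iso}. After the reflection $(x,v)\mapsto(-x,-v)$ if necessary, the classical solution begins with a shock of speed $s_0<0$, which joins $U_L$ to a state $U_*$. We use the following classical facts \cite[Chapters 17 and 18]{Smoller}.
\begin{itemize}
\item We have $\tau_*<\tau_L$ and $-c(U_*)<s_0$, and the entropy inequality is strict on the shock.
\item The states behind a left-going shock issuing from $U_L$ form a smooth curve parametrized by $\tau$. Along it $p$ is strictly decreasing and $v$ is strictly increasing in $\tau$.
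\item There is an increasing $C^1$ function $\phi$ such that a state near $U_*$ is joined to $U_R$ by a right-going wave, preceded for \eqref{E_full} by a stationary contact discontinuity, if and only if $v=\phi(p)$.
\end{itemize}

For a state $U$ and $a\ge0$, let $Z^a(U)$ be the point of $\R^5$ which has the same $\tau$ and $v$ as $U$ and satisfies
\[
R=\frac{p''}{2}a^2,\qquad D=c^2a^2,\qquad F=c^3a^2-\kappa a^3 .
\]
Thus $Z^0(U)\in K_S$, while $(Z^a(U),S)\in\cO^+$ if $U$ is close to $U_*$ and $a>0$ is small.

We denote by $[\,\cdot\,]$ the right value minus the left value across a front, and by $\langle\,\cdot\,\rangle$ the mean of the two. On a front with speed $\sigma$ the first two components of $\cL Z$ vanish if and only if
\begin{equation}\label{E_RH}
[v]=-\sigma[\tau],\qquad [\pi]=-\sigma^2[\tau].
\end{equation}
In that case $[\pi v]=\sigma[v^2/2]-\sigma\langle\pi\rangle[\tau]$, so the third component has density
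\begin{equation}\label{E_RH3}
[Q-\sigma E]=[F-\sigma D]-\sigma\big([e]+\langle\pi\rangle[\tau]\big).
\end{equation}
We say that a front with speed $\sigma<0$ is \emph{strictly dissipative} if \eqref{E_RH} holds and moreover
\[
[Q-\sigma E]=0,\quad [S]>0\quad\mbox{for \eqref{E_full}},\qquad\qquad [Q-\sigma E]<0\quad\mbox{for \eqref{E_iso}}.
\]

The following lemma inserts behind the shock a thin layer of right-going sound, which is emitted by the shock and absorbed on a second ray. It does not use \eqref{E_H}.

\begin{lemma}\label{L_fan}
Fix $s_1\in(s_0,0)$. For every small $a>0$ there are a speed $s$ and states $U_1,U_2$, converging to $s_0$, $U_*$, $U_*$ as $a\to0$, such that:
\begin{enumerate}
\item the front from $Z^0(U_L)$ to $Z^a(U_1)$ with speed $s$ is strictly dissipative;
\item the front from $Z^a(U_1)$ to $Z^0(U_2)$ with speed $s_1$ is strictly dissipative;
\item $v_2=\phi(p(U_2))$.
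\end{enumerate}
\end{lemma}

\begin{proof}
Step 1. We regard $\tau_1$ as a parameter close to $\tau_*$. On the first front, \eqref{E_RH} determines $s<0$ and $v_1$ as smooth functions of $(\tau_1,S_1,a)$. For \eqref{E_full} we must also make \eqref{E_RH3} vanish, that is
\[
[e]+\langle\pi\rangle[\tau]=[F/s-D].
\]
For $a=0$ this is the Hugoniot relation. At $U_1=U_*$ the derivative of its left-hand side with respect to $S_1$ is
\[
p_*\Big(\frac{\tau_*}{\gamma-1}+\frac{\tau_*-\tau_L}{2}\Big)=p_L\Big(\frac{\tau_L}{\gamma-1}+\frac{\tau_L-\tau_*}{2}\Big)>0,
\]
where the equality is the Hugoniot relation itself. So $S_1$ is a smooth function of $(\tau_1,a)$. In both cases we obtain $s$ and $U_1$ depending smoothly on $(\tau_1,a)$, and for $a=0$ they describe the shock curve. The entropy inequality is strict at $(\tau_*,0)$, hence (1) holds near this point.

Step 2. The number $s_1$ is not a characteristic speed at $U_*$, since $-c(U_*)<s_1<0$. By the inverse function theorem, the jump conditions with speed $s_1$ for the conserved quantities determine $U_2$ as a smooth function of $(\tau_1,a)$, with $U_2=U_1+O(a^2)$. Across this front
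\[
[e]+\langle\pi\rangle[\tau]=\partial_Se\,[S]+O(a^4),\qquad [F-s_1D]=-(c-s_1)c^2a^2+O(a^3).
\]
For \eqref{E_iso} the term $\partial_Se\,[S]$ is absent, and \eqref{E_RH3} is negative for small $a>0$. For \eqref{E_full} the quantity \eqref{E_RH3} vanishes, so that
\[
|s_1|\,\partial_Se\,[S]=(c-s_1)c^2a^2+O(a^3)>0 .
\]
Since $\partial_Se>0$, this proves (2).

Step 3. The function $v_2-\phi(p(U_2))$ is continuous in $(\tau_1,a)$. For $a=0$ we have $U_2=U_1$, so this function is strictly increasing in $\tau_1$ and vanishes at $\tau_*$. Hence for small $a$ it has a zero $\tau_1(a)$ with $\tau_1(a)\to\tau_*$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T_full} and \ref{T_iso} under \eqref{E_H}, and of Theorem \ref{T_structure}]
Fix a small $r$ and then a small $a>0$. With the notation of Lemma \ref{L_fan}, let
\[
\Omega:=\{st<x<s_1t\},\qquad \vartheta(t):=\frac{\e t}{1+t},
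\]
where $\e\ge0$. For $t>0$ we define $\bar U=U_L$ in $\{x<st\}$ and $\bar U=U_1$ in $\Omega$. In $\{x>s_1t\}$ we let $\bar U$ be the classical solution of the Riemann problem $(U_2,U_R)$. By Lemma \ref{L_fan}(3) its waves have nonnegative speeds.

Outside $\Omega$ we set $\bar Z=Z^0(\bar U)$, and $S$ is the entropy of $\bar U$. Inside $\Omega$ we set
\[
(\bar Z,S)=\big(Z^a(U_1),\,S_1+\vartheta\big)\quad\mbox{for \eqref{E_full}},\qquad
\bar Z=Z^a(U_1)-(0,0,0,\vartheta,0)\quad\mbox{for \eqref{E_iso}}.
\]
If $\e$ is small enough, then $(\bar Z,S)\in\cO$ in $\Omega$ and both sides of $\Omega$ remain strictly dissipative. Therefore, for $t>0$,
\[
\cL\bar Z=0,\quad \mu:=-S_t\le0\quad\mbox{for \eqref{E_full}},\qquad\qquad \cL\bar Z=(0,0,\mu),\quad \mu\le0\quad\mbox{for \eqref{E_iso}}.
\]
In both cases $\mu$ has density $-\vartheta'(t)$ in $\Omega$.

Let $W_j$ be given by Proposition \ref{P_ci} and set $Z_j:=\bar Z+W_j$. Then $Z_j\in K_S$ a.e. and $\cL Z_j=\cL\bar Z$. The first two components of $Z_j$, together with $S$ in the case of \eqref{E_full}, thus form an entropy solution with entropy production $\mu$. It is continuous in time with values in $L^1_\loc$, and it takes the given initial datum. It determines $Z_j$, and the $W_j$ are nonzero and tend weakly$^*$ to zero, so infinitely many of these solutions are distinct. Their values lie in a prescribed neighborhood of the range of the classical solution when $r$ and $a$ are small. The choice $\e>0$ gives Theorem \ref{T_structure}(1).

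To prove Theorem \ref{T_structure}(2), let $U_*$ be the given state. We apply Proposition \ref{P_ci} with $\Omega=\R^2$, $S=S_*$ and $\bar Z=Z^a(U_*)$. This gives entropy solutions with $\mu=0$ and values within distance $r$ of $U_*$. Along this sequence $\tau_j$ converges weakly$^*$ to $\tau_*$, while $p(\tau_j,S_*)$ converges weakly$^*$ to $p(U_*)+p''(U_*)a^2/2$. Hence no subsequence converges strongly.
\end{proof}

\begin{remark}
The solutions of \eqref{E_iso} just constructed have no strong left trace on the ray $x=s_1t$. Indeed, such a trace would be joined to $U_2$ by a jump with speed $s_1$. Since $p(\tau)+s_1^2\tau$ is injective near $\tau_*$, for small $r$ the trace would equal $U_2$, and $\mu$ would not charge the ray. This contradicts Lemma \ref{L_fan}(2), and it explains why the uniqueness results of \cite{LV,CKV} do not apply.

Talamini \cite{Talamini} proved that a bounded weak solution of a strictly hyperbolic, genuinely nonlinear $2\times2$ system has strong traces on Lipschitz curves if the production of every $C^2$ entropy is a measure. Near $U_*$ each $C^2$ entropy is a difference of convex ones. So our solutions violate the inequality for some entropy which is convex near $U_*$, although they dissipate the energy.
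\end{remark}

When $\gamma=3$ the quantity $\zeta$ cannot be adjusted by oscillations, because in Eulerian coordinates the momentum flux is twice the energy density. We impose $\zeta=0$ and use those coordinates.

\begin{proof}[Proof of Theorems \ref{T_full} and \ref{T_iso} for $\gamma=3$]
Here $e=\tau p/2$ and $k=\tau/2$, so that
\[
\zeta=E-\frac{v^2+\tau\pi}{2}.
\]
This function is affine along admissible lines. The hypersurface $\cH:=\{\zeta=0,\ \tau>0\}$ contains all the sets $K_S$ and all the points $Z^a(U)$.

Step 1. Lemma \ref{L_split} holds for $Z\in\cH$, with the whole segment contained in $\cH$. To see this, take $\lambda=0$ and $\omega=p''/4$ in its proof. The derivative of $\zeta$ along the line is then $b-R(0)/2=0$, so $\zeta$ vanishes identically on it. Only the two equations given by \eqref{E_first} remain. They determine $Y_\pm$ because $\pm1$ are simple roots of $P$, and Step 3 of that proof is unchanged.

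Step 2. The map
\[
\Psi(Z)=(m_0,m_1,m_2,m_3):=\frac1\tau\big(1,\ v,\ 2E,\ 2Ev+2\tau Q\big)
\]
is a diffeomorphism from $\cH$ onto $\{m_0>0\}\subset\R^4$. On $K_S$ its components are the Eulerian density, the momentum, the momentum flux, and twice the energy flux; the third one is also twice the energy density. Denoting by $z$ the Eulerian space variable, the balances of mass, momentum and energy are thus expressed by the operator
\[
\cL'm:=\big(\partial_tm_i+\partial_zm_{i+1}\big)_{i=0,1,2}.
\]
For $Z\in\cH$, $s\in\R$ and $\sigma:=v+s\tau$ we have
\[
m_1-\sigma m_0=-s,\qquad m_2-\sigma m_1=\pi-sv,\qquad m_3-\sigma m_2=2(Q-sE).
\]
The quantities $\sigma$, $\pi-sv$ and $Q-sE$ are constant along a segment parallel to $\n(s,\beta)$. Hence $\Psi$ maps the admissible segments in $\cH$ onto the segments parallel to the vectors $(1,\sigma,\sigma^2,\sigma^3)$. Lemma \ref{L_wave} holds for $\cL'$ and these directions, with
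\[
W_i=(-\partial_t)^i\partial_z^{3-i}\big(N^{-3}\chi H(N(z-\sigma t))\big),\qquad H'''=h .
\]
So Proposition \ref{P_ci} holds, with the same proof, for $\cL'$ and the open set $\{(\Psi(Z),S):(Z,S)\in\cO,\ Z\in\cH\}$.

Step 3. Take the field $(\bar Z,S)$ constructed above with $\e=0$, and move each ray $x=st$ to $z=(v+s\tau)t$. By the three identities of Step 2, $\Psi(\bar Z)$ satisfies the Eulerian balance laws and entropy inequality, and it is constant in a wedge. We perturb it there by the Eulerian version of Proposition \ref{P_ci}. This does not change $\cL'm$. It does not change $\partial_t(m_0S)+\partial_z(m_1S)$ either, because $S$ is constant in the wedge. We obtain infinitely many entropy solutions in Eulerian coordinates, with values as close as we wish to the range of the classical solution. By \cite{Wagner} they give infinitely many entropy solutions in Lagrangian coordinates.
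\end{proof}

\begin{proof}[Proof of Corollary \ref{C_Lip}]
Let $\hat U(x/t)$ be a weak left-going rarefaction wave near the given state, with left state $U_R$ and right state $U_L$. For $0\le t<T$ the map $\hat U(x/(t-T))$ is a locally Lipschitz solution. At time $T$ it reaches the Riemann datum $(U_L,U_R)$, whose classical solution contains a left-going shock. We continue it by the solutions of Theorem \ref{T_full} or Theorem \ref{T_iso}. The initial datum has small variation if the wave is weak, and its Lipschitz constant is $O(1/T)$.
\end{proof}

It remains to compare the dissipation of our solutions with that of the shock.

\begin{proof}[Proof of Theorem \ref{T_rate}]
Now $U_R=U_*$. We take $\e=0$ in the construction above. All the resulting solutions have the same entropy production as the self-similar field $\bar Z$. Their dissipation up to time $T$ is therefore $T(\mathrm{const}-\mathcal E)$, where $\mathcal E:=\int_{-M}^M\bar E(1,x)\,dx$, the number $M$ is large, and the constant depends only on $M$ and on the data. We must show that $\mathcal E$ can be made smaller than its value $\mathcal E_0$ for the shock.

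Let $\ell:=\tau_L-\tau_*>0$, and let $R>0$ be the pressure defect in $\Omega$. In the rest of the proof $c$ and $k$ are evaluated at $\tau_*$. We linearize \eqref{E_RH} on the two rays, together with the condition $v_2=\phi(p(\tau_2))$, around $R=0$. Denoting by $\Delta$ the deviations from $s_0$ and $U_*$, we find
\begin{gather*}
\Delta v_1=-s_0\Delta\tau_1+\ell\,\Delta s,\qquad (c^2-s_0^2)\Delta\tau_1=R-2s_0\ell\,\Delta s,\\
\Delta v_2-\Delta v_1=-s_1(\Delta\tau_2-\Delta\tau_1),\qquad (c^2-s_1^2)(\Delta\tau_2-\Delta\tau_1)=-R,\qquad \Delta v_2=-c\,\Delta\tau_2 .
\end{gather*}
The last three equations give $\Delta v_1+c\,\Delta\tau_1=R/(c+s_1)$, and then the first two determine $\Delta s$. The linear system is thus nonsingular. Consequently $U_1-U_*$ and $U_2-U_*$ are $O(R)$, and
\[
s-s_0=-\frac{(s_1-s_0)R}{\ell(c-s_0)(c+s_1)}+o(R).
\]

Let $\eta:=e+v^2/2$, and let $\eta_*(U)$ be $\eta(U)$ minus its first-order Taylor polynomial at $U_*$. The integral of $\bar U(1,\cdot)$ over $[-M,M]$ is determined by the data. Moreover $\eta_*(\bar U)=O(R^2)$ for $x>st$, and $D=kR+o(R)$ in $\Omega$. Hence
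\begin{align*}
\mathcal E-\mathcal E_0&=(s-s_0)\,\eta_*(U_L)+(s_1-s_0)kR+o(R)\\
&=(s_1-s_0)R\left(k-\frac{\eta_*(U_L)}{\ell(c-s_0)(c+s_1)}\right)+o(R).
\end{align*}
We choose $s_1$ close to $s_0$ and then $a$ small. It is then enough to prove that
\[
\Theta:=\eta_*(U_L)-k\ell(c^2-s_0^2)>0 .
\]
By the Rankine--Hugoniot conditions $\Theta=\Theta(\tau_L)$, where
\[
\Theta(y)=\frac{(p_*-p(y))(y-\tau_*)}{2}+e(y)-e(\tau_*)+p_*(y-\tau_*)-k\big(p(y)-p_*+c^2(y-\tau_*)\big).
\]
We have $\Theta(\tau_*)=\Theta'(\tau_*)=0$. Since $k=2\tau_*/(\gamma+1)$,
\[
\Theta''(y)=-2p'(y)-p''(y)\Big(\frac{y-\tau_*}{2}+k\Big)=\frac{\gamma(3-\gamma)}{2}\,y^{-\gamma-2}(y-\tau_*).
\]
This is positive for $y>\tau_*$ when $\gamma<3$. Therefore $\Theta(\tau_L)>0$, as required.
\end{proof}

\end{document}
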